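# A Constant-Factor Approximation for Directed Multicut in Low-Treewidth Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

In the *Directed Multicut* problem, the input is an $n$-vertex digraph with arc costs and a list of source–sink pairs. The task is to delete a cheapest set of arcs so that no source can reach its own sink. On general digraphs the problem is Label-Cover hard. On digraphs of treewidth $w$, the best ratio we are aware of is $O(w\log n)$. Constant ratios were known for special cases such as series-parallel digraphs and bounded pathwidth.

Our main result is a deterministic constant-factor approximation for every fixed treewidth. The algorithm runs in time $f(w)\cdot n^{O(1)}$, and its ratio is $\min\{2^{2^{O(w)}},\,O(\log w+\log\log n)\}$. The problem is APX-hard at treewidth two, so a constant is the best possible order.

We start from a framework of Chalermsook, Das, Even, Laekhanukit and Vaz, in which a dynamic program (DP) over connection sets is turned into a linear program (LP) that carries the global demands. Their rounding by repeated sampling loses a logarithmic factor. We replace it with a structural theorem: a random cut that separates each of many ancestor–descendant pairs with constant probability can be converted, at a constant loss in cost, into one cut that separates them all.

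## 1 Introduction

Cut problems ask for the cheapest way to destroy prescribed connections in a network. With one source and one sink, this is the minimum cut problem. With many pairs it becomes NP-hard, and its approximability depends strongly on whether the network is directed.

In **Directed Multicut**, we are given a digraph $G=(V,E)$ on $n$ vertices, costs $c:E\to\mathbb{Q}_{\ge0}$, and pairs $(s_1,t_1),\dots,(s_h,t_h)$ with $s_i\ne t_i$. A *multicut* is a set $Z\subseteq E$ such that $G-Z$ has no path from $s_i$ to $t_i$, for any $i$. We want a multicut of minimum cost. The treewidth $w$ of $G$ is that of the underlying undirected graph, and the pairs are unrestricted.

The undirected problem has an $O(\log h)$-approximation [GVY96] and an $O(\log w)$-approximation [FFI+24]. The second bound comes from partitioning the graph into pieces of small diameter. In a digraph, a piece of small diameter does not certify that the right paths have been cut, and the known bounds for treewidth $w$ grow with $n$. This leads to the following question.

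> Does Directed Multicut have a constant-factor approximation on digraphs of bounded treewidth?

We show that it does.

### 1.1 Related Work

For general digraphs, the ratio $\tilde O(n^{11/23})$ of Agarwal, Alon and Charikar [AAC07] was recently improved to $n^{1/3+o(1)}$ by Bodwin and Samborska [BS26]. For planar digraphs, Kawarabayashi and Sidiropoulos [KS21] obtained $O(\log^2n)$. Chekuri and Jain [CJ26] extended this to vertex costs and noted that a constant factor has not been ruled out.

The closest results concern bounded treewidth. Growing balls around separator vertices, as in the quasipartitions of Mémoli, Sidiropoulos and Sridhar [MSS18], gives the ratio $O(w\log n)$. An and Filtser [AF26] recently proved the same bound for the flow-cut gap of directed sparsest cut. Salmasi, Sidiropoulos and Sridhar [SSS19] proved constant flow-cut gaps for series-parallel digraphs and for bounded pathwidth. All of these works round the standard distance relaxation. Călinescu, Fernandes and Reed [CFR03] gave an approximation scheme when the costs are unit and both degree and treewidth are bounded.

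Our relaxation follows Chalermsook et al. [CDE+18] and their precursor [CDLV17]. They encode connectivity in a DP table, unfold the table so that each cell remembers its ancestors, and write an LP over the result to solve group network design problems. Related lifted LPs were used for undirected sparsest cut in [CKR10, GTW13]. To get fixed-parameter running time, we borrow the grouping of levels from Cohen-Addad, Mömke and Verdugo [CMV22], and the splitting of a demand into few hops from [CKM+24].

### 1.2 Hardness of Approximating Directed Multicut

On general digraphs, there is no $2^{\Omega(\log^{1-\epsilon}n)}$-approximation unless $\mathsf{NP}\subseteq\mathsf{ZPP}$ [CK09].

At treewidth two the problem still contains Vertex Cover, by a directed version of the star reduction in [GVY97]. Take a hub $r$. For each vertex $v$ of the Vertex Cover instance, add a unit-cost triangle $r\to v^-\to v^+\to r$. For each edge $uv$, add the pair $(u^-,v^+)$. A demand path that enters the triangle of $v$ uses the arc $v^-v^+$, so minimum multicuts correspond to minimum vertex covers. Hence there is no approximation scheme unless $\mathsf P=\mathsf{NP}$.

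### 1.3 Our Results & Techniques

**Theorem 1.1.** *Directed Multicut on digraphs of treewidth $w$ has a deterministic approximation algorithm with ratio*
$$\min\bigl\{2^{2^{O(w)}},\ O(\log w+\log\log n)\bigr\}.$$
*Its running time is $2^{2^{O(w^2)}}$ times a polynomial in the input size, of degree independent of $w$. The same holds when vertices are deleted instead of arcs.*

The first bound answers the question above. The second is exponentially smaller than $O(w\log n)$ in both parameters. We do not know whether the ratio must grow with $w$, and we make no claim about planar digraphs or about the standard flow-cut gap.

**From a DP to a random cut.** Every path from $s_i$ to $t_i$ passes through a vertex $x$ in a bag above both terminals. A multicut must therefore block $s_i\to x$ or block $x\to t_i$. A DP can enforce any fixed list of such ancestor–descendant conditions, but it cannot decide which of the two to block for all pairs at once.

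We let an LP over the DP table make these decisions. Its solution defines a random arc set $F$, and we keep the conditions that $F$ satisfies with constant probability. The DP then finds the cheapest set satisfying all of them. The work lies in showing that this set costs $O(\mathbb E\,c(F))$.

**Further technical overview.** For a single source, ball growing converts constant probability into certainty. Doing this for every separator vertex charges an arc once for each of its $\Theta(w\log n)$ ancestor vertices. We remove this repeated charging in two steps.

First, we call a node of the decomposition *clean* if $F$ induces a likely reachability relation on its bag. We enforce all likely relations once. Afterwards, an arc of $F$ is charged only to its lowest clean ancestor.

Second, we handle pairs in distant bags by placing checkpoints on the decomposition tree in at most $2^{O(w)}$ rounds. Each round lowers the number of distinct reachable sets between consecutive checkpoints. This step is inspired by Simon's factorization forests [Sim90], their top-down version due to Colcombet [Col07], and the stabilization of matrices over the tropical semiring [Sim94]. We use none of these as a black box.

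**Organization.** Section 2 fixes notation. Section 3 states the structural theorem and introduces clean nodes. Section 4 treats distant bags, and Section 5 gives the algorithm. The deferred proofs are in Appendices A–C.

## 2 Preliminaries

We remove loops and merge parallel arcs by adding their costs.

**Tree decomposition.** We use the following standard result.

**Lemma 2.1** ([BDD+16, Bod88]). *Given a graph of treewidth $w$, one can compute in time $2^{O(w)}n^{O(1)}$ a rooted tree decomposition $\mathcal T$ in which every node has at most two children, every bag has at most $k=O(w)$ vertices, and the height is at most $H=O(\log n)$. The hidden constants are absolute.*

We take $k,H\ge2$. The bag of node $a$ is $X_a$. We write $a\preceq b$ if $a$ is an ancestor of $b$ or $a=b$. Each arc is assigned to the topmost node whose bag contains both of its ends, and $E_a$ is the set of arcs assigned to $a$. The digraph $G_a$ consists of the vertices and arcs of the nodes in the subtree of $a$.

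The bags containing a given vertex form a connected subtree, which gives the following fact.

**Observation 2.2.** *If a vertex of $G_q$ lies in a bag outside the subtree of $q$, then it lies in $X_q$ and in the bag of the parent of $q$. This applies in particular if it is incident to an arc outside $G_q$.*

**Connection sets and operators.** For relations $B,B'$ and a set $S$, write
$$BB'=\{(u,v):\exists y,\ (u,y)\in B,\ (y,v)\in B'\},\qquad SB=\{v:\exists u\in S,\ (u,v)\in B\}.$$
For $Z\subseteq E$ and $a\preceq b$, define
$$\Lambda_Z(a,b)=\{(u,v)\in X_a\times X_b:\ u\text{ reaches }v\text{ in }G_a-Z\},\qquad \Gamma_Z(a)=\Lambda_Z(a,a).$$
Every vertex reaches itself. These relations can only shrink as $Z$ grows. We write $\bar\Lambda_Z$ for the same notion in the reversed digraph.

The relation $\Gamma_Z(a)$ is the directed form of the local connection set of [CDE+18], and part (iii) below is the directed form of their local rule.

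**Lemma 2.3.** *For every $Z\subseteq E$:*

1. *(i) If $a\preceq q\preceq b$, then $\Lambda_Z(a,b)=\Lambda_Z(a,q)\,\Lambda_Z(q,b)$.*
2. *(ii) If $q$ is a child of $a$, then $\Lambda_Z(a,q)=\Gamma_Z(a)\,\Gamma_Z(q)$.*
3. *(iii) $\Gamma_Z(a)$ is the restriction to $X_a$ of the reflexive transitive closure of $(E_a\setminus Z)\cup\bigcup_{q\text{ child of }a}\Gamma_Z(q)$.*

The proof is in Appendix A. By (i) and (ii), $\Lambda_Z(a,b)$ is the product of the relations $\Gamma_Z$ along the tree path from $a$ to $b$. Likewise, $\bar\Lambda_Z(a,b)$ is the product of their transposes.

## 3 New Key Concept: Charging to Clean Nodes

In this section and the next, $F$ is an arbitrary random subset of $E$, and $C=\mathbb E\,c(F)$. An *outcome* is a value that $F$ takes with positive probability.

A relation $B\subseteq X_a\times X_b$ is **$\gamma$-safe** if
$$\Pr[(u,v)\notin\Lambda_F(a,b)]\le\gamma\qquad\text{for every }(u,v)\in B.$$
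The nodes $a,b$ will be clear from context. By Lemma 2.3(i) and the union bound, the product of a $\gamma$-safe and a $\gamma'$-safe relation on consecutive tree paths is $(\gamma+\gamma')$-safe.

**Theorem 3.1.** *There is a set $Z\subseteq E$ such that, for all $a\preceq b$ and all $(u,v)\in\Lambda_Z(a,b)$,*
$$\Pr[(u,v)\notin\Lambda_F(a,b)]<1/4,$$
*and $c(Z)\le\alpha C$, where $\alpha=\min\{2^{2^{O(k)}},\,O(\log(kH))\}$. Every arc of $Z$ belongs to some outcome of $F$.*

In words, $Z$ separates every ancestor–descendant pair that $F$ separates with probability at least $1/4$.

**A warmup: the bound $O(\log(kH))$.** Let $Z_1$ be the union of $K$ independent samples of $F$. For each node $a$ and each $u\in X_a$, define
$$\pi(v)=\Pr[u\text{ does not reach }v\text{ in }G_a-F].$$
Then $\pi(u)=0$. For an arc $e=(v,v')$ of $G_a$, if $u$ reaches $v$ but not $v'$, then $e\in F$. Hence $\pi(v')-\pi(v)\le\Pr[e\in F]$.

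Draw $\theta$ uniformly from $(1/8,1/4]$. Delete $e$ if $\pi(v)<\theta\le\pi(v')$ and $u$ reaches $v'$ in $G_a-Z_1$. Let $Z$ consist of $Z_1$ and all arcs deleted for some $(a,u)$. Every vertex that $u$ reaches in $G_a-Z$ has $\pi<\theta\le1/4$, as required.

The arc $e$ can be deleted for $(a,u)$ only if $\pi(v')>1/8$. In that case $u$ reaches $v'$ in $G_a-Z_1$ with probability at most $(7/8)^K$. So $e$ is deleted for $(a,u)$ with probability at most $8(7/8)^K\Pr[e\in F]$. At most $k(H+1)$ choices of $(a,u)$ have $e$ in $G_a$. Therefore
$$\mathbb E\,c(Z)\le\bigl(K+8k(H+1)(7/8)^K\bigr)C,$$
and $K=O(\log(kH))$ proves the second bound of Theorem 3.1.

**High-level intuition.** To remove the dependence on $H$, we must stop the ancestors of an arc from paying for it separately. Suppose our cut already enforces, at a node $q$, the relation that $F$ induces there. Then no ancestor of $q$ needs any arc of $F$ inside $G_q$. There are boundedly many relations on a bag, so we can afford to enforce all the likely ones.

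**Clean nodes and owners.** Set
$$\eta=\tfrac14(k+4)^{-2^k}.$$
A relation $\sigma$ on $X_a$ is **heavy** at $a$ if $\Pr[\Gamma_F(a)=\sigma]\ge\eta2^{-k^2}$. In a given outcome, node $a$ is **clean** if $\Gamma_F(a)$ is heavy. There are at most $2^{k^2}$ relations on $X_a$, so
$$\Pr[a\text{ is not clean}]\le\eta.\tag{1}$$

The **owner** of an arc $e\in F$ is the lowest clean node $a$ with $e$ in $G_a$, if there is one. A **region** is a connected set $R$ of nodes, and its *top* is its highest node. Let $F^R$ be the set of arcs of $F$ whose owner is in $R$. An arc has at most one owner, so pairwise disjoint regions satisfy
$$\sum_R\mathbb E\,c(F^R)\le C.\tag{2}$$

The next three lemmas are proved in Appendix A. The first says that only the arcs owned by a region matter within it.

**Lemma 3.2.** *Fix an outcome $F$ and a region $R$ whose top $p$ is clean. Suppose $\Gamma_Z(q)\subseteq\Gamma_F(q)$ for every clean descendant $q\notin R$ of $p$. Then $\Lambda_{Z\cup F^R}(a,b)\subseteq\Lambda_F(a,b)$ for all $a\preceq b$ in $R$.*

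**Lemma 3.3.** *There is a set $Z_0$ with $c(Z_0)\le2^{k^2}C/\eta$ such that $\Gamma_{Z_0}(a)\subseteq\sigma$ for every node $a$ and every $\sigma$ heavy at $a$.*

Thus every $Z\supseteq Z_0$ satisfies the assumption on $Z$ in Lemma 3.2, in every outcome. By (1), each $\Gamma_{Z_0}(a)$ is $\eta$-safe.

**Lemma 3.4.** *Let $Z\subseteq E$, and let $R$ be a region with top $p$. There is a set $Z_R$ with $c(Z_R)\le(k/\eta)\,\mathbb E\,c(F^R)$ such that, for all $b\in R$ and $(u,v)\in\Lambda_{Z\cup Z_R}(p,b)$,*
$$\Pr\bigl[p\text{ is clean and }(u,v)\in\Lambda_{Z\cup F^R}(p,b)\bigr]\ge1-2\eta.$$

## 4 Extension to Distant Bags

Lemma 3.3 handles pairs within a bag. For distant bags, multiplying the relations along the tree path would accumulate an error of $\Theta(\eta H)$. We instead summarize longer and longer paths by single safe relations.

### 4.1 Schemes

For $B\subseteq X_a\times X_b$, let
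$$\operatorname{row}(B)=\{SB:S\subseteq X_a\},\qquad\rho(B)=|\operatorname{row}(B)|.$$
Then $1\le\rho(B)\le2^k$, and $\rho(B)=1$ exactly when $B=\emptyset$. Also $\operatorname{row}(B'B)\subseteq\operatorname{row}(B)$.

An **$(r,\gamma)$-scheme** consists of a set $Z\supseteq Z_0$, a set $T$ of nodes containing the root, and a relation $B_q\subseteq X_{q^-}\times X_q$ for each non-root $q\in T$. Here $q^-$ is the nearest proper ancestor of $q$ in $T$. The nodes of $T$ are called *checkpoints*. We require:

- **(S1)** $\Lambda_Z(q^-,q)\subseteq B_q$, and $B_q$ is $\gamma$-safe.
- **(S2)** $\rho(B_q)\le r$.
- **(S3)** $\Lambda_Z(a,b)$ is $\gamma$-safe whenever $a\preceq b$ and no checkpoint lies strictly between $a$ and $b$.

**Lemma 4.1.** *Let $r\ge2$ and $\gamma\ge2\eta$. If there is an $(r,\gamma)$-scheme with set $Z$, then there is an $(r-1,(k+4)\gamma)$-scheme with a set $Z'$ satisfying $c(Z')\le c(Z)+kC/\eta$.*

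*Proof of the first bound in Theorem 3.1.* Take $Z=Z_0$, make every node a checkpoint, and put $B_q=\Lambda_{Z_0}(q^-,q)$. By Lemma 2.3(ii), this is a $(2^k,2\eta)$-scheme.

Applying Lemma 4.1 a total of $2^k-1$ times gives a $(1,\gamma)$-scheme with
$$\gamma=2\eta(k+4)^{2^k-1},\qquad c(Z)\le(2^{k^2}+k2^k)\,C/\eta=2^{2^{O(k)}}C.$$
Now every $B_q$ is empty. If two checkpoints lie strictly between $a$ and $b$, then $\Lambda_Z(a,b)=\emptyset$ by (S1) and Lemma 2.3(i). Otherwise, (S3) shows that $\Lambda_Z(a,b)$ is $2\gamma$-safe, and $2\gamma=1/(k+4)<1/4$.

All arcs of $Z$ come from Lemmas 3.3 and 3.4, whose proofs use only arcs that occur in outcomes of $F$. The same is true in the warmup. ∎

### 4.2 The Construction

We now give the construction for Lemma 4.1. Its correctness is proved in Appendix B.

**New checkpoints.** We choose $T'\subseteq T$ from the top down, starting with the root. Consider a non-root $q\in T$. Let $q_0$ be its nearest proper ancestor in $T'$, and let
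$$q_0\prec q_1\prec\dots\prec q_m=q$$
be all the old checkpoints on the path from $q_0$ to $q$. Write $B_j=B_{q_j}$.

For $j\ge2$, a **live chain** in an outcome $F$ is a sequence $y_1,\dots,y_j$ such that
$$(y_{i-1},y_i)\in B_i\cap\Lambda_F(q_{i-1},q_i)\qquad\text{for }2\le i\le j.$$
Let $D_j\subseteq X_{q_1}\times X_{q_j}$ be the set of pairs joined by a live chain with probability at least $1-2\eta$. The chain may depend on the outcome. The relation $D_j$ is $2\eta$-safe and is contained in $B_2\cdots B_j$. Define
$$P_m=B_1\cdots B_m,\qquad N_m=\begin{cases}P_m&\text{if }m\le2,\\ B_1D_{m-1}B_m&\text{if }m\ge3.\end{cases}$$
Then $N_m\subseteq P_m$, and $N_m$ is $3\gamma$-safe. We apply the first rule that fits:

1. If $\rho(P_m)<r$, put $q$ in $T'$ and set $B'_q=P_m$.
2. If $\rho(N_m)<r$, put $q$ in $T'$ and set $B'_q=N_m$.
3. Otherwise, say that $q$ is **passed**.

**New arcs.** For each passed checkpoint $q_1$ with $m=1$, let $R(q_1)$ consist of the nodes $b\succeq q_1$ such that the path from $q_1$ to $b$, ends included, has no node of $T'$. This is a region with top $q_1$.

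These regions are disjoint. Indeed, for $b\in R(q_1)$, the node $q_1$ is the first old checkpoint below the nearest $T'$-ancestor of $b$ on the way to $b$.

Apply Lemma 3.4 to $Z$ and each of these regions, and set $Z'=Z\cup\bigcup_RZ_R$. By (2), $c(Z')\le c(Z)+kC/\eta$.

## 5 Algorithm for Directed Multicut

We first build a DP table whose solutions are the arc sets of $G$. We then put an LP on the table and use it to select the conditions that the DP will enforce.

**The table.** Let $\ell=k^2$. A node is **marked** if its depth is a multiple of $\ell$. The **piece** of a marked node $p$ consists of $p$ and its descendants fewer than $\ell$ levels below it. Its **exits** are its descendants exactly $\ell$ levels below it.

A **configuration** $\kappa$ at $p$ specifies a set $Y_\kappa$ of deleted arcs among those assigned to the piece, and a relation $\Gamma_\kappa(q)$ on $X_q$ for each exit $q$. The rule of Lemma 2.3(iii) then defines $\Gamma_\kappa(a)$ for every $a$ in the piece. Products of these relations along tree paths define $\Lambda_\kappa$, and products of their transposes define $\bar\Lambda_\kappa$. The **summary** of $\kappa$ at an exit $q$ is
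$$\operatorname{sum}(\kappa,q)=\bigl(\Gamma_\kappa(q),\ \Lambda_\kappa(p,q),\ \bar\Lambda_\kappa(p,q)\bigr).$$

A **history** $\xi$ of a marked node $p$ lists one triple of relations of this form for each non-root marked node on the path from the root to $p$. A **cell** is a triple $(p,\xi,\kappa)$ in which $\Gamma_\kappa(p)$ equals the first component of the last entry of $\xi$. At the root, $\xi$ is empty and there is no such condition.

A **selection** picks one cell $(p,\xi_p,\kappa_p)$ for each marked node $p$, so that $\xi_q$ is $\xi_p$ followed by $\operatorname{sum}(\kappa_p,q)$ whenever $q$ is an exit of $p$. Its arc set is $\bigcup_pY_{\kappa_p}$.

**Tests and routes.** A **test** is a tuple $(a,u,b,v)$ with $a\preceq b$, $u\in X_a$ and $v\in X_b$, together with a direction.

- A forward test leads from $u$ to $v$. It is *open* for $Z$ if $(u,v)\in\Lambda_Z(a,b)$.
- A backward test leads from $v$ to $u$. It is *open* for $Z$ if $(u,v)\in\bar\Lambda_Z(a,b)$.

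A test that is not open is *closed*. A test is **visible** if $a$ is marked, or if $b$ is in the piece containing $a$ or is an exit of that piece. A **route** for pair $i$ is a sequence of at most four visible tests leading consecutively from $s_i$ to $t_i$.

**Lemma 5.1.**

1. *(i) Every $Z\subseteq E$ is the arc set of exactly one selection.*
2. *(ii) For every visible test $\tau$ there is a marked node $p(\tau)$ such that the cell selected at $p(\tau)$ determines whether $\tau$ is closed for $Z$.*
3. *(iii) $Z$ is a multicut if and only if every route contains a test that is closed for $Z$.*

The proof is in Appendix C.

**The LP.** There is a variable $x_{p,\xi,\kappa}\ge0$ for each cell. For a visible test $\tau$, let $\phi_\tau(x)$ be the sum of the variables of those cells at $p(\tau)$ that declare $\tau$ closed. With all sums restricted to cells, the LP is
$$
\begin{aligned}
\min\quad&\sum_{p,\xi,\kappa}c(Y_\kappa)\,x_{p,\xi,\kappa}\\
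\text{s.t.}\quad&\sum_\kappa x_{\mathrm{root},\emptyset,\kappa}=1,\\
&\sum_{\kappa'}x_{q,\,\xi\sigma,\,\kappa'}=\sum_{\kappa:\ \operatorname{sum}(\kappa,q)=\sigma}x_{p,\xi,\kappa}&&\text{for all }p,\ \xi,\text{ exits }q\text{ of }p,\text{ and triples }\sigma,\\
&\sum_{\tau\in\mathcal R}\phi_\tau(x)\ge1&&\text{for every route }\mathcal R.
\end{aligned}
$$
By Lemma 5.1, the selection of an optimal multicut gives a feasible solution. So the LP value is at most $\mathrm{OPT}$.

**Algorithm.**

1. Compute an optimal LP solution $x$.
2. Call a visible test $\tau$ **required** if $\phi_\tau(x)\ge1/4$.
3. For each required $\tau$, discard the cells at $p(\tau)$ that declare it open.
4. Output the arc set of a cheapest selection among the remaining cells.

Step 4 is the bottom-up recurrence
$$\operatorname{val}(p,\xi)=\min_\kappa\Bigl(c(Y_\kappa)+\sum_{q\text{ exit of }p}\operatorname{val}\bigl(q,\ \xi\operatorname{sum}(\kappa,q)\bigr)\Bigr).$$
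The minimum ranges over the remaining cells $(p,\xi,\kappa)$, and it is $\infty$ if there are none.

*Proof of Theorem 1.1.* A route has at most four tests, so its LP constraint forces one of them to be required. Any set that closes all required tests is therefore a multicut, by Lemma 5.1(iii). Step 4 returns a cheapest such set. It remains to exhibit a cheap one.

Sample a selection from the top down. At a marked node $p$ with history $\xi$, pick $\kappa$ with probability proportional to $x_{p,\xi,\kappa}$. By the equality constraints and induction on depth, every cell is selected with probability equal to its variable.

Let $F$ be the arc set of this random selection. Then $\mathbb E\,c(F)\le\mathrm{OPT}$, and each visible test $\tau$ is closed for $F$ with probability $\phi_\tau(x)$.

Theorem 3.1 gives a set of cost at most $\alpha\,\mathrm{OPT}$ that closes all required forward tests. Applied to the reversed digraph, it gives such a set for the backward tests. Their union closes all required tests and costs at most $2\alpha\,\mathrm{OPT}$. Substituting $k=O(w)$ and $H=O(\log n)$ gives the ratio. The running time is bounded in Appendix C.

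For vertex deletion, replace each vertex $v$ by an arc $v^-v^+$ of cost $c(v)$, and each arc $uv$ by an undeletable arc $u^+v^-$. Replace the pair $(s_i,t_i)$ by $(s_i^-,t_i^+)$, and make the terminals' arcs undeletable if terminals may not be removed. The treewidth is at most $2w+1$. Allow only configurations that delete no undeletable arc. The argument above still applies, because Theorem 3.1 uses only arcs that occur in outcomes of $F$. ∎

## Appendix A. Details of the Charging to Clean Nodes

*Proof of Lemma 2.3.* In each part, the right side is contained in the left side by concatenating paths.

For the other inclusion in (i), the case $q=a$ follows from reflexivity. Otherwise, take a path in $G_a-Z$ from $u\in X_a$ to $v\in X_b$. Let $y$ be the first vertex of its longest suffix contained in $G_q$; this suffix may consist of $v$ alone. Either $y=u$, or $y$ is the head of an arc outside $G_q$. By Observation 2.2, $y$ lies in $X_q$ and in the bag of the parent of $q$. Splitting the path at $y$ proves (i). When $b=q$ is a child of $a$, the same split proves (ii).

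For (iii), split a path between vertices of $X_a$ into arcs of $E_a$ and maximal subpaths whose arcs lie in one graph $G_q$, with $q$ a child of $a$. By Observation 2.2, each such subpath has both ends in $X_q$. ∎

*Proof of Lemma 3.2.* Let $Q$ be the set of topmost clean nodes among the descendants of $a$ outside $R$. Their subtrees are pairwise disjoint. These subtrees also avoid $R$, since $R$ is connected and contains $a$.

We claim that every arc $e\in F\setminus F^R$ of $G_a$ lies in $G_q$ for some $q\in Q$. Since $p$ is clean, $e$ has an owner $o\succeq p$, and $o\notin R$. Both $o$ and $a$ are ancestors of the node to which $e$ is assigned, so they are comparable. The path from $p$ to $a$ lies in $R$, so $o$ is a proper descendant of $a$. Thus $o$ lies in the subtree of a node of $Q$, which proves the claim.

Now take a path in $G_a-Z-F^R$ from $X_a$ to $X_b$. Consider a maximal subpath whose arcs lie in $G_q$, for some $q\in Q$. The nodes $a$ and $b$ are outside the subtree of $q$, so Observation 2.2 puts both ends of this subpath in $X_q$. They form a pair of $\Gamma_Z(q)\subseteq\Gamma_F(q)$, and we replace the subpath by a path in $G_q-F$.

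By the claim, the arcs that were not replaced are outside $F$. The result is a walk in $G_a-F$ with the original ends. ∎

*Proof of Lemma 3.3.* For each node $a$ and each $\sigma$ heavy at $a$, consider the outcomes with $\Gamma_F(a)=\sigma$. Choose one, $F_{a,\sigma}$, that minimizes $c(F^{\{a\}})$. Let $Z_0=\bigcup_{a,\sigma}F_{a,\sigma}^{\{a\}}$. A minimum is at most the conditional mean, so
$$c\bigl(F_{a,\sigma}^{\{a\}}\bigr)\le\frac{2^{k^2}}{\eta}\,\mathbb E\Bigl[c(F^{\{a\}})\cdot\mathbf 1[\Gamma_F(a)=\sigma]\Bigr].$$
Summing over $\sigma$ and $a$ and using (2) gives the cost bound.

We prove $\Gamma_{Z_0}(a)\subseteq\sigma$ by induction from the leaves. Apply Lemma 3.2 to the outcome $F_{a,\sigma}$, the region $\{a\}$ and the set $Z_0$. The node $a$ is clean in this outcome, and the induction hypothesis supplies the condition on its clean proper descendants. Since $Z_0$ contains $F_{a,\sigma}^{\{a\}}$, the lemma gives $\Gamma_{Z_0}(a)\subseteq\Gamma_{F_{a,\sigma}}(a)=\sigma$. ∎

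*Proof of Lemma 3.4.* Fix $u\in X_p$, and define
$$\pi(v)=\Pr[u\text{ does not reach }v\text{ in }G_p-Z-F^R].$$
Then $\pi(u)=0$, and $\pi(v')-\pi(v)\le\Pr[e\in F^R]$ for each arc $e=(v,v')$ of $G_p-Z$.

For $\theta$ uniform in $(0,\eta]$, the arcs of $G_p-Z$ with $\pi(v)<\theta\le\pi(v')$ have expected total cost at most $\mathbb E\,c(F^R)/\eta$. Fix a value of $\theta$ that achieves this bound, and delete those arcs. Every vertex that $u$ still reaches has $\pi<\eta$.

Let $Z_R$ be the union of the deleted sets over the at most $k$ choices of $u$. Adding the probability in (1) completes the proof. ∎

## Appendix B. Details of the Construction for Distant Bags

We use the notation of Section 4.2. Note that $q_1,\dots,q_{m-1}$ are all passed.

**Lemma B.1.** *If $q_m$ is passed, then $\operatorname{row}(P_m)=\operatorname{row}(B_m)$ and $N_m=P_m$.*

*Proof.* Both $\operatorname{row}(P_m)$ and $\operatorname{row}(N_m)$ are subsets of $\operatorname{row}(B_m)$, which has at most $r$ elements. Neither rule 1 nor rule 2 applied, so both have at least $r$ elements. The three families therefore coincide and have size $r$.

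For $m\le2$ there is nothing more to prove. For $m\ge3$, define maps on $\operatorname{row}(B_1)$ by
$$f(S)=SD_{m-1}B_m,\qquad g(S)=SB_2\cdots B_m.$$
Their images are $\operatorname{row}(N_m)$ and $\operatorname{row}(P_m)$. Their domain has at most $r$ elements, so both maps are bijections onto $\operatorname{row}(B_m)$. Hence $\sum_S|f(S)|=\sum_S|g(S)|$.

Since $f(S)\subseteq g(S)$ for every $S$, it follows that $f=g$. Taking $S=\{u\}B_1$ for each $u\in X_{q_0}$ gives $N_m=P_m$. ∎

**Lemma B.2.** *If $j\ge2$ and $q_j$ is passed, then $\Lambda_{Z'}(q_1,q_j)\subseteq D_j$.*

*Proof.* The region $R=R(q_1)$ contains $q_1,\dots,q_j$. Let $(u,v)\in\Lambda_{Z'}(q_1,q_j)$. By Lemma 3.4, with probability at least $1-2\eta$ the node $q_1$ is clean and $(u,v)\in\Lambda_{Z\cup F^R}(q_1,q_j)$.

In such an outcome, Lemma 2.3(i) gives vertices $u=y_1,\dots,y_j=v$ with $(y_{i-1},y_i)\in\Lambda_{Z\cup F^R}(q_{i-1},q_i)$. Each of these pairs lies in $B_i$ by (S1), and in $\Lambda_F(q_{i-1},q_i)$ by Lemma 3.2. So they form a live chain. ∎

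The next lemma is what stops the error from accumulating. After one step, the set reachable from an arbitrary vertex equals a set reachable from $X_{q_0}$, and the relations $D_j$ control such sets.

**Lemma B.3.** *If $q_j$ is passed and $1\le i\le j-2$, then $B_{i+1}\cdots B_j$ is $(k+2)\gamma$-safe.*

*Proof.* Let $(y,y')\in B_{i+1}\cdots B_j$, and put $S=\{y\}B_{i+1}$. By Lemma B.1 at $q_{i+1}$, we have $S=AP_{i+1}$ for some $A\subseteq X_{q_0}$. By Lemma B.1 at $q_j$,
$$y'\in SB_{i+2}\cdots B_j=AP_j=AB_1D_{j-1}B_j.$$
Fix $z\in AB_1$ and $z'$ with $(z,z')\in D_{j-1}$ and $(z',y')\in B_j$. Consider three events:

- **(a)** A live chain joins $z$ to $z'$. This fails with probability at most $2\eta\le\gamma$.
- **(b)** $(y,y'')\in\Lambda_F(q_i,q_{i+1})$ for all $y''\in S$. This fails with probability at most $k\gamma$.
- **(c)** $(z',y')\in\Lambda_F(q_{j-1},q_j)$. This fails with probability at most $\gamma$.

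Suppose all three hold. Since $2\le i+1\le j-1$, the chain in (a) has a vertex $y''$ at $q_{i+1}$. The chain follows the relations $B_2,B_3,\dots$, so
$$y''\in\{z\}B_2\cdots B_{i+1}\subseteq AP_{i+1}=S.$$
In $G_{q_i}-F$ we can therefore go from $y$ to $y''$ by (b), follow the rest of the chain to $z'$, and reach $y'$ by (c). ∎

*Proof of Lemma 4.1.* The cost was bounded in Section 4.2. Condition (S2) holds with $r-1$ by rules 1 and 2.

For (S1), let $q=q_m\in T'$.

- Suppose $B'_q=P_m$. Then $\Lambda_{Z'}(q_0,q)\subseteq P_m$ by Lemma 2.3(i) and the old (S1). Either $m=1$ and $P_m=B_1$, or $P_m=N_{m-1}B_m$ by Lemma B.1. In both cases $P_m$ is $4\gamma$-safe.
- Suppose rule 2 was applied. Then $N_m\ne P_m$, so $m\ge3$. Splitting at $q_1$ and $q_{m-1}$ and using Lemma B.2 gives $\Lambda_{Z'}(q_0,q)\subseteq B_1D_{m-1}B_m=N_m$. This relation is $3\gamma$-safe.

For (S3), let $a\preceq b$ have no node of $T'$ strictly between them. If at most two old checkpoints lie strictly between them, the old (S3) shows that $\Lambda_{Z'}(a,b)$ is $3\gamma$-safe.

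Otherwise, those checkpoints are all passed. In the numbering defined by the last of them, they are $q_i,\dots,q_j$ with $1\le i\le j-2$. Then
$$\Lambda_{Z'}(a,b)\subseteq\Lambda_Z(a,q_i)\,(B_{i+1}\cdots B_j)\,\Lambda_Z(q_j,b).$$
The outer factors are $\gamma$-safe by the old (S3). The middle factor is $(k+2)\gamma$-safe by Lemma B.3. The product is therefore $(k+4)\gamma$-safe. ∎

## Appendix C. Details of the DP for Directed Multicut

### C.1 Correctness

*Proof of Lemma 5.1.* (i) Take a selection with arc set $Z$. The relation that $\kappa_p$ specifies at an exit $q$ equals $\Gamma_{\kappa_q}(q)$, by the definitions of cells and selections. Induction from the leaves, using Lemma 2.3(iii), shows that every relation $\Gamma_{\kappa_p}(a)$ equals $\Gamma_Z(a)$. So $Z$ determines all configurations and all histories. Conversely, for any $Z$, these true relations define a selection.

(ii) If $b$ is in the piece containing $a$ or is one of its exits, let $p(\tau)$ be the marked node of that piece. Its configuration gives $\Lambda_Z(a,b)$ and $\bar\Lambda_Z(a,b)$.

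Otherwise $a$ is marked, and we let $p=p(\tau)$ be the marked node of the piece containing $b$. Multiplying entries of the history gives $\Lambda_Z(a,p)$, and the configuration gives $\Lambda_Z(p,b)$. Their product is $\Lambda_Z(a,b)$. The backward case is the same.

(iii) If all tests on a route are open, their paths concatenate to a walk from $s_i$ to $t_i$ in $G-Z$.

Conversely, take a path from $s_i$ to $t_i$ in $G-Z$. The nodes whose bags meet this path form a connected subtree. Let $a$ be its top, and let $u\in X_a$ be a vertex of the path. The whole path lies in $G_a$, and every bag containing $s_i$ or $t_i$ is in the subtree of $a$. This gives an open backward test leading from $s_i$ to $u$, and an open forward test leading from $u$ to $t_i$.

If either test is not visible, split it by Lemma 2.3(i) at the first marked node below $a$ on its tree path. Both parts are visible and open. We obtain a route of at most four open tests. ∎

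### C.2 Running Time Analysis

The tree has fewer than $2^{H+1}=n^{O(1)}$ nodes. A piece has fewer than $2^\ell$ nodes and at most $2^\ell$ exits. Hence a marked node has at most $2^{k^22^{\ell+1}}$ configurations.

A history has at most $H/\ell$ entries, each with at most $2^{3k^2}$ possible values. Since $\ell=k^2$, a marked node has at most $2^{3H}=n^{O(1)}$ histories.

There are $k^2n^{O(1)}$ tests, and so $k^8n^{O(1)}$ routes. The table and the LP therefore have size $2^{2^{O(k^2)}}n^{O(1)}$. Every step of the algorithm takes time polynomial in this size and the input length. This completes the proof of Theorem 1.1.

## References

- **[AAC07]** A. Agarwal, N. Alon, M. Charikar. Improved approximation for directed cut problems. STOC 2007.
- **[AF26]** S. An, A. Filtser. Directed low diameter decomposition for structured digraphs. arXiv:2606.31560.
- **[BDD+16]** H. Bodlaender, P. Drange, M. Dregi, F. Fomin, D. Lokshtanov, M. Pilipczuk. A $c^kn$ 5-approximation algorithm for treewidth. SIAM J. Comput., 2016.
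- **[Bod88]** H. Bodlaender. NC-algorithms for graphs with small treewidth. WG 1988.
- **[BS26]** G. Bodwin, L. Samborska. Improved upper bounds for the directed flow-cut gap. arXiv:2604.03412.
- **[CDE+18]** P. Chalermsook, S. Das, G. Even, B. Laekhanukit, D. Vaz. Survivable network design for group connectivity in low-treewidth graphs. arXiv:1802.10403.
- **[CDLV17]** P. Chalermsook, S. Das, B. Laekhanukit, D. Vaz. Beyond metric embedding: approximating group Steiner trees on bounded treewidth graphs. SODA 2017.
- **[CFR03]** G. Călinescu, C. Fernandes, B. Reed. Multicuts in unweighted graphs and digraphs with bounded degree and bounded tree-width. J. Algorithms, 2003.
- **[CJ26]** C. Chekuri, R. Jain. Node-weighted multicut in planar digraphs. arXiv:2601.20038.
- **[CK09]** J. Chuzhoy, S. Khanna. Polynomial flow-cut gaps and hardness of directed cut problems. J. ACM, 2009.
- **[CKM+24]** P. Chalermsook, M. Kaul, M. Mnich, J. Spoerhase, S. Uniyal, D. Vaz. Approximating sparsest cut in low-treewidth graphs via combinatorial diameter. ACM Trans. Algorithms, 2024.
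- **[CKR10]** E. Chlamtáč, R. Krauthgamer, P. Raghavendra. Approximating sparsest cut in graphs of bounded treewidth. APPROX 2010.
- **[CMV22]** V. Cohen-Addad, T. Mömke, V. Verdugo. A 2-approximation for the bounded treewidth sparsest cut problem in FPT time. IPCO 2022.
- **[Col07]** T. Colcombet. A combinatorial theorem for trees. ICALP 2007.
- **[FFI+24]** A. Filtser, T. Friedrich, D. Issac, N. Kumar, H. Le, N. Mallek, Z. Zeif. Optimal padded decomposition for bounded treewidth graphs. arXiv, 2024.
- **[GTW13]** A. Gupta, K. Talwar, D. Witmer. Sparsest cut on bounded treewidth graphs: algorithms and hardness results. STOC 2013.
- **[GVY96]** N. Garg, V. Vazirani, M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. SIAM J. Comput., 1996.
- **[GVY97]** N. Garg, V. Vazirani, M. Yannakakis. Primal-dual approximation algorithms for integral flow and multicut in trees. Algorithmica, 1997.
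- **[KS21]** K. Kawarabayashi, A. Sidiropoulos. Embeddings of planar quasimetrics into directed $\ell_1$ and polylogarithmic approximation for directed sparsest-cut. FOCS 2021.
- **[MSS18]** F. Mémoli, A. Sidiropoulos, V. Sridhar. Quasimetric embeddings and their applications. Algorithmica, 2018.
- **[Sim90]** I. Simon. Factorization forests of finite height. Theoret. Comput. Sci., 1990.
- **[Sim94]** I. Simon. On semigroups of matrices over the tropical semiring. RAIRO Inform. Théor. Appl., 1994.
- **[SSS19]** A. Salmasi, A. Sidiropoulos, V. Sridhar. On constant multi-commodity flow-cut gaps for families of directed minor-free graphs. SODA 2019.
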